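\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[margin=22mm]{geometry}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\floor}[1]{\lfloor#1\rfloor}
\newcommand{\E}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Multiplicative independence of Beatty sequences in natural density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Yip recently proved a joint Erd\H{o}s--Kac law for several Beatty sequences. Such laws involve only the small prime factors. Frantzikinakis conjectured a much stronger form of independence: if $1,\alpha_1,\dots,\alpha_k$ are linearly independent over $\QQ$, then multiplicative functions with values in $[-1,1]$ are uncorrelated along $\floor{\alpha_1n},\dots,\floor{\alpha_kn}$ in logarithmic mean. Ter\"av\"ainen and Walker settled the case $k=2$.

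We prove the conjecture for every $k$, and with ordinary averages in place of logarithmic ones. In particular, the analogue of Chowla's conjecture holds in all orders: every sign pattern of the Liouville function at $n,\floor{\alpha_1n+\beta_1},\dots,\floor{\alpha_kn+\beta_k}$ has natural density $2^{-k-1}$. The largest prime factors of these integers obey independent Dickman laws. The main step is a compression argument which allows Tao's entropy method to be used at a single scale.
\end{abstract}

\section{Introduction}

Erd\H{o}s and Kac~\cite{EK} showed that the number $\omega(n)$ of distinct prime factors of a random integer $n\leq N$ is approximately normal, with mean and variance $\log\log N$. Banks and Shparlinski~\cite{BS} obtained the same law along a Beatty sequence. Crn\v{c}evi\'c, Hern\'andez, Rizk, Sereesuchart and Tao~\cite{CHRST} found that the limits for $n$ and $\floor{\alpha n}$ are independent when $\alpha$ is irrational, and Yip extended this to any number of sequences.

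\begin{thm}[Yip~\cite{Yip}]\label{yip}
Let $\alpha_1,\dots,\alpha_k>0$ have pairwise irrational ratios, and let $\beta_1,\dots,\beta_k\in\mathbb R$. For uniformly random $n\leq N$, the vector
\begin{equation}\label{EKvector}
\left(\frac{\omega(\floor{\alpha_in+\beta_i})-\log\log N}{\sqrt{\log\log N}}\right)_{1\leq i\leq k}
\end{equation}
tends in law to a standard Gaussian vector as $N\to\infty$.
\end{thm}

Behind these results lies the belief that unrelated Beatty sequences factorise independently. Theorem~\ref{yip} tests this belief only on prime factors of size $N^{o(1)}$. It does not detect the largest prime factor, or the parity of the number of prime factors. The following conjecture does; see~\cite[Problem 2]{Fr} and~\cite[Conjecture 1.1]{TW}. Here $\E^{\log}$ is the average with weights $1/n$.

\begin{conj}[Frantzikinakis]\label{frantz}
Let $\alpha_1,\dots,\alpha_k>0$, with $1,\alpha_1,\dots,\alpha_k$ linearly independent over $\QQ$. For multiplicative $f_1,\dots,f_k:\mathbb N\to[-1,1]$,
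\[
\lim_{N\to\infty}\E^{\log}_{n\leq N}\prod_{i=1}^kf_i(\floor{\alpha_in})=\prod_{i=1}^k\lim_{N\to\infty}\E^{\log}_{n\leq N}f_i(n).
\]
\end{conj}

Ter\"av\"ainen and Walker~\cite{TW} proved this for $k=2$, following the treatment of the pair $n,\floor{\alpha n}$ in~\cite{CHRST}. For $k\geq3$ they bounded the discrepancy between the two sides by a constant less than $1$. Both papers keep the logarithmic weights, which go back to Tao's work on Chowla's conjecture~\cite{Tao}. For two linear forms with integer coefficients, these weights were recently removed by OpenAI~\cite{OAI1}, building on Helfgott--Radziwi\l\l~\cite{HR} and Pilatte~\cite{Pil}; see also~\cite{OAI3,Lic}. That proof rests on expansion in graphs, and concerns two-point correlations.

We prove Conjecture~\ref{frantz} for all $k$, without logarithmic weights.

\begin{thm}\label{main}
Let $\alpha_1,\dots,\alpha_k>0$, with $1,\alpha_1,\dots,\alpha_k$ linearly independent over $\QQ$, and let $\beta_1,\dots,\beta_k\in\mathbb R$. As $N\to\infty$, uniformly over multiplicative $f_0,\dots,f_k:\mathbb N\to[-1,1]$,
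\[
\E_{n\leq N}\,f_0(n)\prod_{i=1}^kf_i(\floor{\alpha_in+\beta_i})=\prod_{i=0}^k\E_{n\leq N}f_i(n)+o(1).
\]
\end{thm}

The means on the right converge by Wirsing's theorem, so Conjecture~\ref{frantz} follows by partial summation. Theorem~\ref{main} comes from repeated use of the next result, in which just one slope has to be independent of the rest.

\begin{thm}\label{general}
Let $\alpha_1,\dots,\alpha_k>0$ have pairwise irrational ratios, and suppose that $\alpha_1$ is not in the $\QQ$-span of $1,\alpha_2,\dots,\alpha_k$. Let $\beta_1,\dots,\beta_k\in\mathbb R$. Let $f_1,\dots,f_k$ be complex multiplicative functions bounded by $1$, which may depend on $N$.

\textup{(a)} If $f_1$ is real, then
\[
\E_{n\leq N}\prod_{i=1}^kf_i(\floor{\alpha_in+\beta_i})=\Big(\E_{n\leq N}f_1(n)\Big)\,\E_{n\leq N}\prod_{i=2}^kf_i(\floor{\alpha_in+\beta_i})+o(1).
\]
\textup{(b)} The left-hand side is $o(1)$ if, for every fixed $C$,
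\begin{equation}\label{nonpret}
\inf_{|t|\leq CN}\sum_{p\leq N}\frac{1-\operatorname{Re}f_1(p)p^{-it}}{p}\to\infty .
\end{equation}
\end{thm}

We record three consequences. Let $\lambda$ be the Liouville function, $P^+$ the largest prime factor, and $\varrho$ the Dickman function.

\begin{cor}\label{cor}
Let $\alpha_i,\beta_i$ be as in Theorem~\ref{main}. For uniformly random $n\leq N$, put $n_0=n$ and $n_i=\floor{\alpha_in+\beta_i}$. The following hold as $N\to\infty$.
\begin{enumerate}
\item The vector $(\lambda(n_0),\dots,\lambda(n_k))$ becomes uniformly distributed on $\{-1,1\}^{k+1}$.
\item For fixed $u_0,\dots,u_k\geq1$, the probability that $P^+(n_i)\leq N^{1/u_i}$ for all $i$ tends to $\prod_i\varrho(u_i)$. Each ordering of $P^+(n_0),\dots,P^+(n_k)$ has natural density $1/(k+1)!$.
\item For fixed $q$, the vector $(\omega(n_1),\dots,\omega(n_k))$ becomes uniformly distributed modulo $q$, and asymptotically independent of \eqref{EKvector}.
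\end{enumerate}
\end{cor}

Apart from classical results, the only arithmetic input is the work of Matom\"aki and Radziwi\l\l~\cite{MR} and of Matom\"aki, Radziwi\l\l{} and Tao~\cite{MRT} on short intervals.

\textbf{Organisation of the paper.} After an outline in Section~\ref{outline}, we reduce Theorem~\ref{general} to Proposition~\ref{core} in Section~\ref{equiv}. That proposition is proved in Sections~\ref{compress}--\ref{decouple}. Theorem~\ref{main} and Corollary~\ref{cor} are deduced in Section~\ref{conseq}.

\textbf{Notation.} The symbol $\E$ denotes an expectation, or a uniform average over a finite set. The closed unit disc is $\DD$, and $\{x\}=x-\floor x$. In Sections~\ref{outline}--\ref{decouple}, $p$ and $q$ are primes. Multiplicative functions are taken to vanish at non-positive integers. Implied constants may depend on $k$, the $\alpha_i,\beta_i$, and the fixed parameters of the weight $u$ in Proposition~\ref{core}.

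\section{Outline of the proof}\label{outline}

Put $F(x)=f(\floor{x+\beta})$. Let $p$ and $q$ be large primes of nearly equal size. If $q$ divides $\floor{x/p+\beta}$, then usually $p\floor{x/p+\beta}=q\floor{x/q+\beta}$, so multiplicativity ties $F(x/p)$ to $F(x/q)$. Such exchanges do not change the scale.

We write the correlation as the mean of $\prod_iF_i(\alpha_iy/p)$ over a random real $y$ and over the primes $p$ in a narrow band $\cP_*$. Suppose that $F_i(\alpha_iy/p)$ could be predicted from $\floor{\alpha_iy}\bmod p$ and from data $Z$, common to all $p$, with entropy much less than $|\cP_*|$. As in~\cite{Tao}, $Z$ would be almost independent of the residues modulo most $p$. The first factor could then be averaged separately from the others, and the Matom\"aki--Radziwi\l\l{} theorem would apply. We construct such data in three steps.

First, we replace each $F_i$ by a structured part. For this part, the vector $(F_i(x/\sigma))_{\sigma\in B}$ is close to one of a small number of codewords, where $B$ is a block of integers with many prime factors. Padding by many auxiliary primes is an idea of~\cite{OAI1,OAI2}. We combine it with dual functions, as in~\cite{Gow}, and with random sampling, as in~\cite{KT}.

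Second, we enlarge $B$ by $K$ further prime factors. The code is so small that a codeword can be recognised from the entries at which an exchange with a sparse set of primes is possible. We deduce that a proportion of the new data which is exponentially small in $K$ predicts nearly all of it. Decoding one prime at a time would let the errors grow with $K$. We avoid this by following conditional variances along a filtration, where the errors are orthogonal. This is Proposition~\ref{enlarge}, the heart of the paper. Its use of conditional variances is reminiscent of correlation rounding~\cite{BRS}.

Third, after two such enlargements, we exchange a product of $K$ primes for one prime $p$ of the same size. There are about as many such primes as products. The exponential saving therefore brings the entropy below $|\cP_*|$.

\section{Equivariant functions}\label{equiv}

Fix a non-principal ultrafilter on $\mathbb N$, and write $\lim_N$ for limits along it. It suffices to prove Theorem~\ref{general} for these limits.

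For $X>0$, let $\mu_X$ be the probability measure $\frac12\min(x/X,X/x)\,dx/x$ on $(0,\infty)$. If $x\sim\mu_X$, then $\gamma x\sim\mu_{\gamma X}$, and
\begin{equation}\label{scale}
\mu_{\gamma X}\leq\max(\gamma,\gamma^{-1})\,\mu_X .
\end{equation}
We use the following form of the Kronecker--Weyl theorem without further comment. If $\zeta_1,\dots,\zeta_d$ are linearly independent over $\QQ$ and $M$ is fixed, then $(\zeta_1x,\dots,\zeta_dx)$ equidistributes in $(\mathbb R/M\mathbb Z)^d$ as $X\to\infty$.

A \emph{function} $F$ will mean a uniformly bounded sequence of Borel functions $F_N:(0,\infty)\to\mathbb C$. We drop the subscript, put $\|F\|^2=\lim_N\E_{x\sim\mu_N}|F(x)|^2$, and identify functions at distance zero. By a diagonal argument, the functions with values in $\DD$ form a complete metric space.

A \emph{band} is a set $\cP(s,\tau)=\{p:s\leq\log p<s+\tau\}$ with $s$ large and $s^{-11}\leq\tau\leq1$. The prime number theorem gives
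\[
|\cP(s,\tau)|\asymp\tau e^s/s,\qquad\delta(\cP(s,\tau))\asymp\tau/s,\qquad\text{where }\delta(S):=\sum_{p\in S}1/p .
\]

\begin{df}
Let $\beta\in\mathbb R$, write $m(x)=\floor{x+\beta}$, and let $\chi$ be a homomorphism from $\QQ_{>0}$ to the unit circle. A function $F$ is \emph{$(\beta,\chi)$-equivariant} if
\[
1_{m(\gamma x)=\gamma m(x)}\,\big(F(\gamma x)-\chi(\gamma)F(x)\big)
\]
is the zero function for every fixed $\gamma\in\QQ_{>0}$ composed of sufficiently large primes. It is \emph{flat} if the norm of $x\mapsto\E_{p\in\cP(s,\tau)}\chi(p)F(e^sx/p)$ tends to zero as $\tau\to0$, uniformly over bands.
\end{df}

\begin{prop}\label{core}
Let $\alpha_i,\beta_i$ be as in Theorem~\ref{general}. Let $F_i$ be $(\beta_i,\chi_i)$-equivariant for each $i$, and let $F_1$ be flat. Fix $0<t_1<t_2$ and $0<\xi<1$, and put $u(t)=1_{t_1N<t\leq t_2N}1_{\{t\}<\xi}$. Then
\begin{equation}\label{corr}
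\lim_N\int_0^\infty u(t)\prod_{i=1}^kF_i(\alpha_it)\,\frac{dt}t=0 .
\end{equation}
\end{prop}

As $t_1,t_2$ are arbitrary, we obtain an equivalent statement on replacing $dt/t$ by $dt/N$ or by $d\mu_N(t)$.

To verify flatness we use~\cite[Theorem 3]{MR} and~\cite[Theorem A.2]{MRT}, with the parameters there chosen as $\eta=1/12$, $Q_1=H$ and $P_1=\exp(\sqrt{\log H})$.

\begin{thm}[Matom\"aki, Radziwi\l\l{} and Tao]\label{short}
Let $H$ be large and fixed. For $j\geq1$ put $P_j=\exp(j^{4j}(\log H)^{j-1/2})$ and $Q_j=\exp(j^{4j+2}(\log H)^j)$. Let $\mathcal S$ consist of the integers in $[X,2X]$ with a prime factor in $[P_j,Q_j]$ whenever $Q_j\leq\exp(\sqrt{\log X})$. For multiplicative $f:\mathbb N\to\DD$, possibly depending on $X$, we have
\[
\frac1X\int_X^{2X}\Big|\frac1H\sum_{x\leq n\leq x+H,\ n\in\mathcal S}f(n)-\mathfrak a\Big|^2dx\ll\exp\Big(-\frac{\sqrt{\log H}}{13}\Big)+o_{X\to\infty}(1)
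\]
in each of the following cases: $f$ is real and $\mathfrak a=X^{-1}\sum_{n\in\mathcal S}f(n)$; or $\mathfrak a=0$ and $\inf_{|t|\leq X}\sum_{p\leq X}(1-\operatorname{Re}f(p)p^{-it})/p\to\infty$.
\end{thm}

We also need two facts about multiplicative $f:\mathbb N\to[-1,1]$. Its means over $[1,N]$ and $[CN,2CN]$ differ by $o(1)$ for fixed $C$, uniformly in $f$; this follows from~\cite[Lemma 4]{MR}. Moreover, by Hall and Tenenbaum~\cite{HT},
\begin{equation}\label{HT}
\E_{n\leq X}f(n)\ll\exp\Big(-\frac14\sum_{p\leq X}\frac{1-f(p)}p\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{general} from Proposition~\ref{core}]
Put $f_i^\infty(p)=\lim_Nf_i(p)$. If $\sum_p(1-|f_i^\infty(p)|)/p$ diverges for some $i$, the theorem follows from \eqref{HT} applied to $|f_i|$. Otherwise choose $\chi_i$ with $\sum_p|f_i^\infty(p)-\chi_i(p)|/p<\infty$. In case (a), take $\chi_1$ real, and take $\chi_1=1$ if possible.

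Fix a large $Q_0$, and let $Q(N)\to\infty$ slowly along the ultrafilter. Redefine $f_i(p^j)=\chi_i(p)^j$ for $Q_0<p\leq Q(N)$. This preserves \eqref{nonpret}, and changes the averages in the theorem by amounts which vanish as $Q_0\to\infty$. So we may assume that $f_i(\floor{x+\beta_i})$ is $(\beta_i,\chi_i)$-equivariant.

Let $\mathfrak m=\lim_N\E_{n\leq N}f_1(n)$ in case (a), and $\mathfrak m=0$ in case (b). By \eqref{HT}, $\mathfrak m=0$ unless $\chi_1=1$. Hence $F_1(x)=f_1(\floor{x+\beta_1})-\mathfrak m$ is equivariant.

We check that $F_1$ is flat, dropping the index $1$. Let $\cP=\cP(s,\tau)$ and $H=e^s$, and let $X$ be a fixed multiple of $N$. For $x\in[X,2X]$, consider
\[
T(x)=\E_{p\in\cP}\chi(p)f(m(x/p))=\E_{p\in\cP}f(p\,m(x/p)).
\]
Here $p\,m(x/p)$ is the multiple of $p$ in $(x+(\beta-1)p,x+\beta p]$. Replace this interval by $I_x=(x+(\beta-1)H,x+\beta H]$, count integers with several prime factors in $\cP$ only once, and discard integers outside $\mathcal S$. In mean over $x$, these changes cost $O(\tau)$, $O(\delta(\cP))$ and $O(s^{-1/2})$, the last by the upper bound sieve. What remains is
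\[
\frac1{|\cP|}\sum_{n\in I_x\cap\mathcal S}(f(n)-f'(n)),
\]
where $f'$ is the restriction of $f$ to integers without prime factors in $\cP$. Apply Theorem~\ref{short} to $f$ and $f'$. Since $H/|\cP|\ll s^{12}$, the function $T$ is within $o_{\tau\to0}(1)$ of a constant in mean. In case (b) the constant is zero. In case (a), averaging $T$ shows that it may be taken to be $\mathfrak m\,\E_p\chi(p)$. As $T$ is bounded, flatness follows by dyadic decomposition.

Now apply Proposition~\ref{core}, with the measure $dt/N$, to $F_1$ and to $F_i(x)=f_i(\floor{x+\beta_i})$ for $i\geq2$. For small $\xi$, the product $\prod_iF_i(\alpha_it)$ is constant on $[n,n+\xi)$ for all $n$ outside a set of upper density $O(\xi)$. Divide by $\xi$, take $t_2=1$, and let $t_1$ and $\xi$ tend to zero.
\end{proof}

\section{Compressible functions}\label{compress}

\subsection{Blocks}

A \emph{block} $B$ is a finite Cartesian product of finite sets of primes, equipped with a \emph{centre} $c>0$. We let $\sigma$ be a uniformly random element of $B$. In arithmetic expressions, a tuple stands for the product of its entries. Thus $|B|\leq\max B$. For $g\in\mathbb C^B$, put $\|g\|_B^2=\E_\sigma|g(\sigma)|^2$. Let $L_B$ be the least common multiple of the elements of $B$, and let $\pi_B(v)=\mathbb P(\sigma\mid v)$.

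\begin{df}
The \emph{reading} of $F$ at $x$ is $F[x]=(F(x/\sigma))_{\sigma\in B}$. Given $\beta$, the \emph{vertex} of $\sigma$ at $x$ is $v(\sigma)=\sigma\,m(x/\sigma)$. The \emph{environment} of $B$ at $x$ consists of $\floor x\bmod L_B^2$ and the integers $\floor{\{x\}+\beta\sigma}$ for $\sigma\in B$.
\end{df}

The environment takes at most $L_B^2(|B|+1)$ values. Since
\begin{equation}\label{floor}
m(x/\sigma)=\left\lfloor\frac{\floor x+\floor{\{x\}+\beta\sigma}}{\sigma}\right\rfloor,
\end{equation}
it determines $v(\sigma)-\floor x$, $m(x/\sigma)\bmod L_B$ and $\pi_B(v(\sigma))$ for every $\sigma$.

Let $\cQ_b=\{p:b<(\log p)^3\leq b+1\}$. Then $\delta(\cQ_b)\sim1/(3b)$, and $\log p$ varies by at most $b^{-2/3}$ on $\cQ_b$. The \emph{standard block} with parameters $r,b_0,b_1$ is
\[
B=\prod_{b_0\leq b<b_1}\cQ_b^{\,r},\qquad c=\exp(\E\log\sigma).
\]
\textbf{From now on, $o(1)$ refers to the following order of limits:} first $\lim_N$, then $b_1\to\infty$, then $b_0\to\infty$, and finally $r\to\infty$, taking upper limits where necessary. We usually omit $\lim_N$ in front of expectations. In particular, every set of primes below is fixed before $N$ grows. Put
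\[
\ell=b_1^2,\quad\kappa=\frac1{10k},\quad W=\sum_b\delta(\cQ_b),\quad\Delta=(r+1)^W,\quad D=\prod_b\frac{|\cQ_b|^r}{r!},\quad\rho=\frac{\Delta^{1+\kappa}}D,
\]
where $b$ ranges over $b_0\leq b<b_1$. For large $b_1$ we have
\begin{equation}\label{sizes}
\max B\leq e^\ell,\qquad W\sim\tfrac16\log\ell,\qquad D\geq e^{b_1},\qquad\log(L_B|B|)\leq D^{1/3}.
\end{equation}
So $\Delta$ is a power of $\ell$ whose exponent grows with $r$. The variable $\log(\sigma/c)$ is a sum of independent centred terms whose squared ranges add up to $O(rb_0^{-1/3})$. Hence $\sigma/c\to1$ in probability, and $\E(\sigma/c+c/\sigma)\ll1$ by Hoeffding's lemma.

Call $\sigma$ \emph{regular} at $x$ if, with $m=m(x/\sigma)$:
\begin{itemize}
\item $1/2\leq\sigma/c\leq2$, and no square of a prime in $\bigcup_b\cQ_b$ divides $\sigma m$;
\item $m$ has at most one prime factor in each $\cQ_b$, and the set $J$ of those $b$ for which it has one satisfies $||J|-W|\leq\kappa W$.
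\end{itemize}
Regularity depends only on the environment. For $x\sim\mu_{Nc}$ it has probability $1-o(1)$. Indeed, repeated primes and two prime factors in one $\cQ_b$ have total probability $\ll\sum_b(r^2/|\cQ_b|+b^{-2})$, and Chebyshev's inequality controls $|J|$. Counting tuples gives
\begin{equation}\label{pi}
\Delta^{1-\kappa}/D\leq\pi_B(v(\sigma))=(r+1)^{|J|}/D\leq\rho\qquad\text{for regular }\sigma .
\end{equation}

\subsection{The structured part}

\begin{df}
A function $F$ is \emph{compressible} if, for every fixed $T$, there are sets $\cC\subset\mathbb C^B$, depending on $N$ and on the standard block, with
\[
\log|\cC|\leq\frac1{\rho\ell^T},\qquad\E_{x\sim\mu_{Nc}}\min_{g\in\cC}\|F[x]-g\|_B^2=o(1).
\]
A function $R$ is \emph{residual} if $\lim_N\int R\Phi\,dx/x=0$ for every compressible $\Phi$ supported in an interval $[N/C,CN]$ with $C$ fixed.
\end{df}

As $T$ is arbitrary, compressible functions are closed under sums, products and composition with Lipschitz maps. By \eqref{scale}, they are closed under fixed dilations and under norm limits. They include indicators of intervals $(t_1N,t_2N]$ and step functions with a fixed integer period, since the readings of these take only $O(L_B|B|)$ values.

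It follows that residual functions are closed under dilations and under multiplication by compressible functions. Approximating the density of $\mu_N$ by step functions shows that $R$ is residual exactly when it is orthogonal to all compressible functions for the inner product of $\|\cdot\|$.

\begin{lem}\label{proj}
Every $F$ with values in $\DD$ has a compressible part $F^\sharp$ with values in $\DD$ such that $F-F^\sharp$ is residual. If $F$ is equivariant or flat, then so is $F^\sharp$.
\end{lem}

\begin{proof}
The compressible functions with values in $\DD$ form a complete convex set. Let $F^\sharp$ be its nearest point to $F$. Radial retraction onto $\DD$ preserves compressibility and does not increase the distance to $F$. So $F^\sharp$ is nearest among all compressible functions, and $F-F^\sharp$ is residual.

The set $\{x:m(\gamma x)=\gamma m(x)\}$ is a periodic union of intervals. If $F$ is equivariant, then $1_{m(\gamma x)=\gamma m(x)}(F^\sharp(\gamma x)-\chi(\gamma)F^\sharp(x))$ is therefore both compressible and residual, and so vanishes. Finally, let $\mathcal A$ be a finite linear combination of dilations. Then $\mathcal AF^\sharp$ is orthogonal to $\mathcal A(F-F^\sharp)$, so $\|\mathcal AF^\sharp\|\leq\|\mathcal AF\|$. This preserves flatness.
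\end{proof}

\begin{prop}\label{dual}
Let the $F_j$ be equivariant and the $\alpha_j$ have pairwise irrational ratios. If some $F_i$ is residual, then \eqref{corr} holds.
\end{prop}

\begin{proof}
We may assume that all the $F_j$ take values in $\DD$. Write $m_j(x)=\floor{x+\beta_j}$, and put
\[
G(z)=u(z/\alpha_i)\prod_{j\neq i}F_j(\alpha_jz/\alpha_i).
\]
We must show that $\lim_N\int F_iG\,dz/z=0$.

\emph{Step 1: the dual function.} Write $z\sim z'$ if $z'/z=m_i(z')/m_i(z)$ and $m_i(z')$ arises from $m_i(z)$ by a permutation of the primes of the following kind. It preserves each $\cQ_b$ with $b_0\leq b<b_1$, fixes all other primes, and fixes the primes whose squares divide $m_i(z)$. Points with $m_i(z)\leq0$ are related only to themselves. This is an equivalence relation involving finitely many ratios $z'/z$. Dilations preserve $dz/z$, so
\[
PG(z)=\E_{z'\sim z}\,\chi_i(z'/z)G(z')
\]
defines an orthogonal projection on $L^2(dz/z)$. By equivariance, $\int F_i\,PG\,dz/z$ and $\int F_iG\,dz/z$ have the same limit in $N$.

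If $z\sim z'$, then $|\log(z'/z)|\leq\varpi(z):=\sum_bb^{-2/3}\#\{p\in\cQ_b:p\mid m_i(z)\}$, and $\varpi$ has mean $O(b_0^{-2/3})$. Thus $PG$ has $L^1$ mass $o(1)$ outside $[\alpha_it_1N/2,2\alpha_it_2N]$.

The range of $P$ decreases with $b_1$ and increases with $b_0$. For nested projections, the squared distance between the images of $G$ is the difference of their squared norms. Hence $PG$ converges in norm, as $b_1\to\infty$ and then $b_0\to\infty$, to a function $G'$ supported in the interval above. As $F_i$ is residual, it suffices to prove that $G'$ is compressible. For this we approximate the reading $PG[x]$, where $x\sim\mu_{Nc}$, on the standard block with the same $b_0,b_1$.

\emph{Step 2: averaging inside the block.} Let $\sigma=(p_{b,a})_{b,\,a\leq r}$ be regular at $x$ for $\beta_i$, and put $z=x/\sigma$. For $b\in J$, let $q_b\in\cQ_b$ divide $m_i(z)$. For $a=(a_b)\in\{1,\dots,r\}^J$, let $\sigma^a$ be obtained from $\sigma$ by replacing each $p_{b,a_b}$ by $q_b$.

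With probability $1-o(1)$, the distance from $z+\beta_i$ to $\mathbb Z$ exceeds $2(1+|\beta_i|)\varpi(z)$. We restrict to this event when estimating errors. The class of $z$ then consists of all the points $z\prod_{b\in J}p_b/q_b$ with $p_b\in\cQ_b$. In particular, $\sigma^a$ has the same vertex as $\sigma$. Put
\[
Y(\sigma)=\E_a\,\chi_i(\sigma/\sigma^a)\,G(x/\sigma^a).
\]
Fix $z$ and let $\sigma$ be uniform. Then $Y$ is the average of a function bounded by $1$ over a grid with $r$ independent samples in each coordinate, and its mean is $PG(z)$. By the Hoeffding decomposition, its variance is at most $1/r$. For regular $\sigma$, the law of $z$ given $\sigma$ is at most $2\mu_N$. So $Y$ approximates $PG[x]$ with mean square error $o(1)$.

Call $\sigma$ \emph{good} if it is regular at $x_j:=\alpha_jx/\alpha_i$ for $\beta_j$, for every $j$, and no prime of $\bigcup_b\cQ_b$ divides both $m_i(x/\sigma)$ and some other $m_j(x_j/\sigma)$. This has probability $1-o(1)$, because $\alpha_j/\alpha_i$ is irrational. For fixed $x$, the map $(\sigma,a)\mapsto(\sigma^a,a)$ is injective and preserves $J$, since the removed primes can be read off from $m_i(x/\sigma^a)$. We may therefore delete from $Y$ the terms with $\sigma^a$ not good, at a cost of $o(1)$.

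\emph{Step 3: sampling the other coordinates.} For $j\neq i$, put $v_j(\sigma)=\sigma\,m_j(x_j/\sigma)$. By equivariance, $\chi_j(\sigma)F_j(x_j/\sigma)$ depends only on $v_j(\sigma)$, up to an error whose mean vanishes under $\lim_N$.

The vertices $v_j(\sigma)$ of good $\sigma$ lie in an interval of length $O(c)$. The sum of $\pi_B$ over this interval is $\ll\E(1+c/\sigma)\ll1$. By \eqref{pi}, there are $O(D\Delta^{\kappa-1})$ such vertices.

Moreover, if $a\neq a'$ and $\sigma^a$ is good, then $v_j(\sigma^a)\neq v_j(\sigma^{a'})$. Otherwise a prime dividing $\sigma^{a'}$ but not $\sigma^a$ would divide both $m_j(x_j/\sigma^a)$ and $m_i(x/\sigma^a)$.

For each $j\neq i$, select each of these vertices independently with probability $\theta=\Delta^{-5\kappa}$. Keep a term of $Y$ only if all its $k-1$ vertices $v_j(\sigma^a)$ are selected, and multiply it by $\theta^{1-k}$. Different terms are kept independently. The result is an unbiased estimate with variance at most
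\[
\theta^{1-k}r^{-|J|}\leq\Delta^{1/2}r^{-0.9W}=o(1).
\]
By Markov's inequality, for each $x$ there is a selection of $O(D\Delta^{-1-4\kappa})$ vertices whose mean square error is at most a constant times this bound.

The estimate can be computed, to within $O(\Delta^{-1/2})$, from the following data: the $k$ environments; the vector $(u(x/(\alpha_i\sigma)))_\sigma$; and, for each selected vertex, one $\sigma$ having that vertex, together with $F_j(x_j/\sigma)$ to within $1/\Delta$. At irregular $\sigma$ we use the estimate zero. By \eqref{sizes}, the logarithm of the number of possible data is at most
\[
\ell^2D\Delta^{-1-4\kappa}=\ell^2\Delta^{-3\kappa}/\rho .
\]
This is at most $1/(\rho\ell^T)$ once $r$ is large.
\end{proof}

By Lemma~\ref{proj} and Proposition~\ref{dual}, we may replace the $F_i$ in Proposition~\ref{core} by their compressible parts, one at a time. \textbf{We assume from now on that the $F_i$ are compressible and take values in $\DD$.}

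\section{Sampling by large primes}

In this section $F$ is equivariant with values in $\DD$, and $B$ is any block with $\max B$ large.

\begin{df}
Let $h\geq1$ and $\rho>0$. An \emph{$(h,\rho)$-code} is a set $\cC\subset\DD^B$, depending on $N$, with $|\cC|\leq e^h$. Call $\sigma$ \emph{light} at $x$ if $\pi_B(v(\sigma))\leq\rho$. Let $\cC(x)$ be obtained from $\cC$ by setting all entries which are not light to zero. The \emph{label} $g(x)$ is a nearest element of $\cC(x)$ to $F[x]$. The \emph{error} $\eta$ of the code is given by $\eta^2=\E_{x\sim\mu_{Nc}}\|F[x]-g(x)\|_B^2$.
\end{df}

By \eqref{pi}, each $F_i$ has an $(h,\rho)$-code on the standard block with $h\rho=\ell^{-200}$ and error $o(1)$.

For disjoint finite sets of primes $S_1,\dots,S_K$, let $A=A(S_1,\dots,S_K)$ be the set of integers divisible by exactly one prime from each $S_i$. Let $d(A)=\prod_i\delta(S_i)(1+O(\delta(S_i)))$ be its density, and put $\nu_A=1_A/d(A)$.

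\begin{lem}\label{sample}
Suppose that all the primes in the $S_i$ exceed $(\max B)^4$. Let $\mathcal U\subset\DD^B$ have at most $e^h$ elements, where $h\geq1$. For $x\sim\mu_X$, with $X$ a fixed multiple of $N$,
\[
\E_x\max_{\phi\in\mathcal U}\Big|\E_\sigma\,\phi(\sigma)1_{\sigma\text{ light}}\big(\nu_A(m(x/\sigma))-1\big)\Big|\ll\frac{\sqrt{h\rho}}{d(A)} .
\]
\end{lem}

\begin{proof}
Condition on the environment, and group the light $\sigma$ according to their vertices. Each group has measure at most $\rho$, and we may assume that $\rho\geq1/|B|$. A prime $q\in\bigcup S_i$ divides $m(x/\sigma)$ exactly when it divides $v(\sigma)$. Distinct vertices differ by less than $q$. So $q$ divides at most one vertex, each with probability $1/q$, independently for different $q$.

Compare this with the model in which all pairs of a prime and a vertex behave independently. The total variation distance is $\ll|B|^2\sum_qq^{-2}\ll|B|^{-2}$, which is acceptable. In the model, the groups belong to $A$ independently with probability $d(A)$. The squares of their measures add up to at most $\rho$. Hoeffding's inequality and a union bound over $\mathcal U$ finish the proof.
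\end{proof}

We must also know that the error of a code is not concentrated on the multiples of the primes we use. For a band $\cP$, put $\nu_{\cP}(m)=\E_{q\in\cP}\,q1_{q\mid m}$. This differs from $\nu_{A(\cP)}$ by $O(\tau)$ in mean. Define
\[
\eta(\cP_1,\dots,\cP_K)^2=\E_{x\sim\mu_{Nc}}\E_\sigma\,|F(x/\sigma)-g(x)(\sigma)|^2\prod_{i=1}^K\nu_{\cP_i}(m(x/\sigma)).
\]

\begin{lem}\label{persist}
Fix $\tau$. Let $s_1,\dots,s_K$ be independent copies of a bounded random variable $s$ with density at most $1/(K^2s)$, such that $\cP(s,\tau)$ is always a band. Then $\E\,\eta(\cP(s_1,\tau),\dots,\cP(s_K,\tau))^2\ll\eta$.
\end{lem}

\begin{proof}
Write $\Phi(m)=\E_s\nu_{\cP(s,\tau)}(m)=\sum_qa_q1_{q\mid m}$. Then $\sum_qa_q/q=1$, and $a_q\ll K^{-2}$ by the estimate for the size of a band. In the expansion of the mean of $\Phi^{2K}$, each successive prime is either new or equal to one of at most $2K$ earlier ones. So this mean is at most $(1+O(1/K))^{2K}\ll1$. The expectation in the lemma is the mean of $\Phi^K|F-g|^2$, and $|F-g|\leq2$. Now apply Cauchy--Schwarz.
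\end{proof}

\begin{lem}\label{exchange}
Let $w,w'$ be fixed integers composed of large primes, with $|\log(w/w')|\leq\varepsilon\leq1$. Let $z\sim\mu_X$, with $X$ a fixed multiple of $N$. Outside an event of probability $O(\varepsilon/w')$, the condition $w'\mid m(z/w)$ implies
\[
w\mid m(z/w')\qquad\text{and}\qquad\chi(w)F(z/w)=\chi(w')F(z/w'),
\]
the latter up to an error whose mean vanishes under $\lim_N$.
\end{lem}

\begin{proof}
Put $\gamma=w/w'$. If $w'\mid m(z/w)$, then $\gamma\,m(z/w)$ is a multiple of $w$. It equals $m(z/w')$ unless $z/w+\beta$ is within $O(\varepsilon)$ of an integer. Now use equivariance.
\end{proof}

\section{Enlarging a block}

\subsection{The variance estimate}

Let $B$ carry an $(h,\rho)$-code for $F$. Let $\cP_i=\cP(s_i,\tau)$, for $i\leq K$, be bands with $e^{s_i}>(\max B)^4$ and $K\tau\leq1$. They need not be distinct. Put $\cW=\cP_1\times\dots\times\cP_K$, and give the block $B\times\cW$ the centre $c'=ce^{s_1+\dots+s_K}$. For $x\sim\mu_{Nc'}$ and $w\in\cW$, write $g_w=g(x/w)$.

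\begin{prop}\label{enlarge}
Let $0<\theta<1/8$, with $\theta|\cP_i|\geq1$ for all $i$. There is a random variable $Z$, consisting of the environment of $B\times\cW$ and at most $(8\theta)^{K/2}|\cW|$ prescribed labels $g_w$, such that
\[
\E_w\E_x\|g_w-\E(g_w\mid Z)\|_B^2\ll\frac1K\sum_{i=1}^K\Big(\eta(\cP_i)+\sqrt\tau+\frac{K\sqrt{h\rho}}{\theta\,\delta(\cP_i)}\Big).
\]
\end{prop}

\begin{proof}
Choose independent uniformly random sets $S_i\subset\cP_i$ of size $\lceil\theta|\cP_i|\rceil$. Call the $i$-th entry of a tuple \emph{outside} if it is not in $S_i$. Let $\cZ_{i,j}(w)$ be the $\sigma$-algebra generated by the environment and by those $g_{w'}$ for which
\begin{itemize}
\item $w'$ agrees with $w$ after its $i$-th entry, and
\item at most $j$ of the first $i$ entries of $w'$ are outside.
\end{itemize}
Let $V(i,j)$ be the mean of $\|g_w-\E(g_w\mid\cZ_{i,j}(w))\|_B^2$ over $x$, $w$ and the random sets. Then $V(0,j)=0$ for $j\geq0$. Put $\varepsilon_i=\sqrt{h\rho}/(\theta\delta(\cP_i))$. We claim that
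\begin{equation}\label{step}
\sum_{j=0}^KV(i,j)\leq\sum_{j=0}^KV(i-1,j)+O\big(\eta(\cP_i)+\sqrt\tau+K\varepsilon_i\big).
\end{equation}
Granting this, sum over $i$. As $V(K,j)$ decreases with $j$, the quantity $V(K,\floor{K/2})$ satisfies the required bound. The $\sigma$-algebra $\cZ_{K,\floor{K/2}}$ does not depend on $w$, and involves at most $2^K(2\theta)^{K/2}|\cW|$ labels. It remains to fix a suitable choice of the sets $S_i$.

To prove \eqref{step}, fix the random sets and the entries after the $i$-th. Write $\cP=\cP_i$ and $S=S_i$. All averages below include an average over the first $i-1$ entries, which we suppress. Let $g_p$ and $m_p(\sigma)$ denote $g_w$ and $m(x/(\sigma w))$ when the $i$-th entry is $p$. For a $\sigma$-algebra $\cZ$ containing the environment, put
\[
V_{\cP}(\cZ)=\E_{p\in\cP}\E_x\|g_p-\E(g_p\mid\cZ)\|_B^2,
\]
and define $V_S(\cZ)$ by averaging over $S$ instead. For $p\in\cP$ and $q\in S$, put
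\begin{align*}
U&=\Big(\frac{|S|}{d(A(S))}\Big)^{1/2}\,1_{m_p(\sigma)\in A(S),\ q\mid m_p(\sigma)}\ \chi(p)\,g_p(\sigma),\\
U'&=\Big(\frac{|\cP|}{d(A(\cP))}\Big)^{1/2}\,1_{m_q(\sigma)\in A(\cP),\ p\mid m_q(\sigma)}\ \chi(q)\,g_q(\sigma).
\end{align*}
Let $\|\cdot\|_2$ be the $L^2$ norm over $x,\sigma,p,q$ and the suppressed entries. Both $U$ and $U'$ have norm at most $1$. We claim that
\begin{equation}\label{twonorms}
\|U-\E(U\mid\cZ)\|_2^2=V_{\cP}(\cZ)+O(\varepsilon_i),\qquad\|U'-\E(U'\mid\cZ)\|_2^2=V_S(\cZ)+O(\varepsilon_i).
\end{equation}
Indeed, the indicators are $\cZ$-measurable. So the first norm is the mean of $\nu_{A(S)}(m_p(\sigma))$ times the conditional variance of $g_p(\sigma)$. This variance is half the mean of $|g'(\sigma)-g''(\sigma)|^2$, where $g',g''$ are conditionally independent copies of $g_p$. Lemma~\ref{sample}, applied to the squared differences of all pairs of codewords, removes the weight. The second identity is proved in the same way. As that lemma is uniform over codewords, it does not matter that $\cZ$ may depend on $S$.

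Both normalising factors have square $(1+O(\tau))e^{s_i}$. Dropping the conditions involving $A(S)$ and $A(\cP)$ costs $O(\tau)$ in squared norm. Replacing the labels by the values of $F$ costs $O(\eta(\cP)^2)$ on average over $S$, by \eqref{scale}. Lemma~\ref{exchange}, used in both directions, then gives
\begin{equation}\label{close}
\E\|U-U'\|_2^2\ll\eta(\cP)^2+\tau,
\end{equation}
where the expectation is over $S$.

Put $\cZ_j'=\cZ_{i,j}(w)$. Let $\cZ_j$ be generated by the environment and by the labels with the fixed later entries, any $i$-th entry, and at most $j$ of the first $i-1$ entries outside. These $\sigma$-algebras interlace:
\[
\cZ_0'\subset\cZ_0\subset\cZ_1'\subset\cZ_1\subset\cdots .
\]
Hence the operators $\Pi_j=\E(\,\cdot\mid\cZ_j)-\E(\,\cdot\mid\cZ_j')$ are mutually orthogonal projections. By \eqref{twonorms},
\[
V_{\cP}(\cZ_j')-V_S(\cZ_j')=V_{\cP}(\cZ_j)-V_S(\cZ_j)+\|\Pi_jU\|_2^2-\|\Pi_jU'\|_2^2+O(\varepsilon_i).
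\]
By orthogonality and Cauchy--Schwarz,
\[
\sum_j\big(\|\Pi_jU\|_2^2-\|\Pi_jU'\|_2^2\big)\leq\|U-U'\|_2\|U+U'\|_2\leq2\|U-U'\|_2 .
\]
Now average over the random sets and the later entries. The mean of $V_{\cP}(\cZ_j')$ is $V(i,j)$. The mean of $V_{\cP}(\cZ_j)-V_S(\cZ_j)$ is zero, because $\cZ_j$ does not depend on $S$. If the $i$-th entry of $w$ lies in $S$, then $\cZ_{i-1,j}(w)\subset\cZ_j'$. Since $\cZ_{i-1,j}(w)$ does not depend on $S$ either, the mean of $V_S(\cZ_j')$ is at most $V(i-1,j)$. Together with \eqref{close}, this proves \eqref{step}.
\end{proof}

\subsection{Two enlargements}\label{two}

Put $\tau=\ell^{-21}$. By Markov's inequality, the bands below can be chosen to work for $F_1,\dots,F_k$ simultaneously. There are only finitely many possible choices, so they may be taken independent of $N$.

\textbf{The first enlargement.} Start from the standard block $B$ and its codes with $h\rho=\ell^{-200}$. Apply Lemma~\ref{persist} with one band and the density $1/(s\log\ell)$ on $[\ell^2,\ell^3]$. This gives a band $\cP=\cP(s,\tau)$ with $\eta(\cP)=o(1)$ and $\delta(\cP)\gg\ell^{-24}$.

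Apply Proposition~\ref{enlarge} to $K_1=\ell^{20}$ copies of $\cP$, with $\theta=\ell^{-50}$. The resulting bound is $o(1)+O(\ell^{20-100+50+24})=o(1)$. So the vectors $(\E(g_w\mid Z)(\sigma))_{\sigma,w}$, one for each value of $Z$, approximate the readings on $B_1=B\times\cP^{K_1}$ with mean square error $o(1)$.

If $m$ has at most $K_1$ prime factors in $\cP$ and $\pi_B(\sigma m)\leq\rho$, then
\[
\pi_{B_1}(\sigma wm)\leq\rho_1:=\rho\,(2K_1/|\cP|)^{K_1}.
\]
Thus entries are light for $\rho_1$ with probability $1-o(1)$. The logarithm of the number of environments of $B_1$ is at most $e^{2s}$, and
\[
\rho_1\big(h(8\theta)^{K_1/2}|\cP|^{K_1}+e^{2s}\big)\leq(32\theta K_1^2)^{K_1/2}+e^{2s-sK_1/2}\leq e^{-K_1}.
\]
Each $F_i$ therefore has an $(h_1,\rho_1)$-code on $B_1$ with error $o(1)$, where
\begin{equation}\label{level1}
h_1\rho_1=\exp(-\ell^{20}),\qquad h_1\leq\exp(2\ell^{23}),\qquad\max B_1\leq\exp(2\ell^{23}).
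\end{equation}
From now on $\sigma$ ranges over $B_1$, and $g$ and $\eta$ refer to these new codes. If $c_1$ is the centre of $B_1$, then $\sigma/c_1\to1$ in probability, because $K_1\tau=1/\ell$.

\textbf{The second enlargement.} Put $K=\ell^4$. Choose $s_1,\dots,s_K$ independently with density $\ell^{-10}/s$ on $[\ell^{30},\ell^{30}\exp(\ell^{10})]$. Put
\[
s_*=s_1+\dots+s_K,\qquad\cP_j=\cP(s_j,\tau),\qquad\cP_*=\cP(s_*,\tau).
\]
One of the summands is at least $s_*/K$, so the density of $s_*$ at $s$ is at most $K^2\ell^{-10}/s$. By Lemma~\ref{persist}, we can fix the $s_j$ so that the bands are disjoint and
\begin{equation}\label{etas}
\frac1K\sum_{j=1}^K\eta(\cP_j)+\eta(\cP_1,\dots,\cP_K)+\eta(\cP_*)=o(1).
\end{equation}
Every one of these bands has $\delta\geq\exp(-2\ell^{10})$. Put $\cW=\cP_1\times\dots\times\cP_K$ and $A=A(\cP_1,\dots,\cP_K)$. Then
\begin{equation}\label{dA}
d(A)=(1+o(1))|\cW|e^{-s_*}\geq\exp(-3\ell^{14}).
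\end{equation}
Let $X=Nc_1e^{s_*}$ and $x\sim\mu_X$. Apply Proposition~\ref{enlarge} to $B_1$, with $\theta=\exp(-\ell^{20}/4)$. By \eqref{level1} and \eqref{etas}, we obtain a new variable $Z$ such that $\hat g_w=\E(g_w\mid Z)$ satisfies
\begin{equation}\label{predict}
\E_w\E_x\|g_w-\hat g_w\|_{B_1}^2=o(1).
\end{equation}
Let $Z^+$ consist of $Z$ and the integers $\floor{\{x\}+\beta\sigma p}$ for $\sigma\in B_1$ and $p\in\cP_*$. Put $L=L_{B_1\times\cW}$. Each $s_j$ is at most $s_*-(K-1)\ell^{30}$, so $\log L\leq\exp(s_*-\ell^{30})$. The logarithm of the number of values of $Z^+$ is therefore
\begin{equation}\label{entropy}
\ll h_1(8\theta)^{K/2}|\cW|+\log L+s_*\ll\exp(s_*-\ell^{24}/10)\ll\exp(-\ell^{20})\,|\cP_*| .
\end{equation}

\section{Decoupling the correlation}\label{decouple}

We first recover the labels $g_p=g(x/p)$, for $p\in\cP_*$, of a single function $F=F_i$. Put $m_p(\sigma)=m(x/(\sigma p))$. By \eqref{floor} and the Chinese remainder theorem, $Z^+$ and $\floor x\bmod p$ determine $m_p(\sigma)\bmod L$ for every $\sigma$. They therefore determine $\cC(x/p)$, and also the vector
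\[
a_p(\sigma)=\begin{cases}\chi(w/p)\,\hat g_w(\sigma)&\text{if }m_p(\sigma)\in A\text{ and }w\text{ is the element of }\cW\text{ dividing it},\\0&\text{if }m_p(\sigma)\notin A.\end{cases}
\]

\begin{lem}\label{decode}
We have
\begin{equation}\label{observed}
\E_{p\in\cP_*}\E_x\E_\sigma\,\nu_A(m_p(\sigma))\,|g_p(\sigma)-a_p(\sigma)|^2=o(1).
\end{equation}
Moreover, there are $\tilde g_p\in\cC(x/p)$, depending only on $Z^+$ and $\floor x\bmod p$, with $\E_p\E_x\|g_p-\tilde g_p\|_{B_1}^2=o(1)$.
\end{lem}

\begin{proof}
By \eqref{dA}, the left-hand side of \eqref{observed} is at most a constant times
\[
e^{s_*}\,\E_{p,w,x,\sigma}\,1_{w\mid m_p(\sigma)}\,|\chi(p)g_p(\sigma)-\chi(w)\hat g_w(\sigma)|^2 .
\]
Replacing $g_p(\sigma)$ by $F(x/(\sigma p))$ costs $O(\eta(\cP_1,\dots,\cP_K)^2)$. As $|\log(p/w)|\leq K\tau$, Lemma~\ref{exchange} bounds the rest by a constant times
\[
K\tau+\E_{w,x,\sigma}\,\nu_{\cP_*}(m(x/(\sigma w)))\,|F(x/(\sigma w))-\hat g_w(\sigma)|^2 .
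\]
Replacing $F(x/(\sigma w))$ by $g_w(\sigma)$ costs $O(\eta(\cP_*)^2)$. By convexity, we may then replace $\hat g_w$ by a copy of $g_w$ which is independent of $x$ given $Z$. Lemma~\ref{sample} removes the weight at a cost of $O(\tau+\sqrt{h_1\rho_1}/\delta(\cP_*))=o(1)$. What is left is twice the quantity in \eqref{predict}. With \eqref{etas}, this proves \eqref{observed}.

Let $\tilde g_p\in\cC(x/p)$ minimise the distance to $a_p$ in the $L^2$ norm weighted by $\nu_A(m_p(\sigma))$. Its weighted distance to $g_p$ is at most twice that of $a_p$. Lemma~\ref{sample} removes this weight too, since $\sqrt{h_1\rho_1}/d(A)=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{core}]
Put $\mathcal I=\lim_N\E_{t\sim\mu_N}u(t)\prod_iF_i(\alpha_it)$. This does not depend on $r,b_0,b_1$, so it suffices to show that $\mathcal I=o(1)$.

Let $y\sim\mu_X$. We use a superscript $(i)$ for the objects attached to $F_i$, evaluated at $x=\alpha_iy$. By \eqref{scale}, all the error estimates above remain valid. Since $\sigma p/(c_1e^{s_*})\to1$ in probability, we may substitute $t=y/(\sigma p)$ and average over $\sigma$ and $p$. Lemma~\ref{decode} gives
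\[
\mathcal I=\E_{p,y,\sigma}\,g_p^{(1)}(\sigma)\Psi_p(\sigma)+o(1),\qquad\Psi_p(\sigma)=u\Big(\frac y{\sigma p}\Big)\prod_{i=2}^k\tilde g_p^{(i)}(\sigma).
\]
The codewords, the patterns of light entries and the readings of $u$ each number at most $\exp(O(h_1))$. So the vector $g_p^{(1)}\Psi_p$ ranges over a set of size $\exp(O(h_1))$. It vanishes at entries which are not light for $F_1$. By Lemma~\ref{sample}, we may insert the weight $\nu_A(m_p^{(1)}(\sigma))$. Then \eqref{observed} gives
\begin{equation}\label{product}
\mathcal I=\E_{p,y,\sigma}\,\Phi_p(\sigma)\Psi_p(\sigma)+o(1),\qquad\Phi_p(\sigma)=\nu_A(m_p^{(1)}(\sigma))\,a_p^{(1)}(\sigma).
\end{equation}

\emph{Separating the two factors.} Choose a basis $\zeta_2,\dots,\zeta_d$ of the additive group generated by $1,\alpha_2,\dots,\alpha_k$. By hypothesis, $\alpha_1,\zeta_2,\dots,\zeta_d$ are linearly independent over $\QQ$. Put
\[
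R_p=\floor{\alpha_1y}\bmod p,\qquad R_p'=(\floor{\zeta_jy}\bmod p)_{2\leq j\leq d}.
\]
Each of $\floor y,\floor{\alpha_2y},\dots,\floor{\alpha_ky}$ is a fixed integer combination of the $\floor{\zeta_jy}$ plus a bounded carry. Let $\mathbf Z$ consist of these carries, the $k$ variables $Z^+$, the residue $\floor y\bmod L$, and the quantities
\[
\floor{\{y\}-\xi\sigma p},\qquad1_{t_1N<y/(\sigma p)\leq t_2N}\qquad(\sigma\in B_1,\ p\in\cP_*).
\]
Then $\Phi_p$ is a function of $(\mathbf Z,R_p)$. Since $\{t\}<\xi$ exactly when $\floor t\neq\floor{t-\xi}$, the vector $\Psi_p$ is a function of $(\mathbf Z,R_p')$. The formulas defining them make sense for all values of the residues.

The Shannon entropy $\mathbf H(\mathbf Z)$ obeys the bound \eqref{entropy}. The pairs $(R_p,R_p')$ are jointly uniform in the limit. Subadditivity of entropy gives
\[
\lim_N\sum_{p\in\cP_*}\big(d\log p-\mathbf H(R_p,R_p'\mid\mathbf Z)\big)\leq\lim_N\mathbf H(\mathbf Z)\ll\exp(-\ell^{20})\,|\cP_*| .
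\]
By Pinsker's inequality, making $(R_p,R_p')$ uniform and independent of $\mathbf Z$ changes the joint law by $O(\exp(-\ell^{20}/2))$ in total variation, on average over $p$. We have $|\Phi_p|\leq\exp(3\ell^{14})$ and $|\Psi_p|\leq1$. Hence \eqref{product} gives
\begin{equation}\label{separated}
|\mathcal I|\leq\E_{p,\sigma}\E_{\mathbf Z}\,\big|\E_R\,\Phi_p(\sigma)\big|+o(1),
\end{equation}
where $R$ is a uniform residue modulo $p$ used in place of $R_p$.

\emph{The remaining average.} We drop the index $1$. The function $\sum_{w\in\cW}1_{w\mid m}-1_A(m)$ is non-negative, with mean $o(d(A))$. Using $R$ in place of $R_p$ does not change the limiting law of $m_p(\sigma)\bmod L$. So in \eqref{separated} we may replace $\Phi_p(\sigma)$ by
\[
\frac1{d(A)}\sum_{w\in\cW}1_{w\mid m_p(\sigma)}\,\chi(w/p)\,\hat g_w(\sigma).
\]
Write $m_p(\sigma)=\floor{M/p}$ with $M=\floor{x/\sigma+\beta p}$. Given $\mathbf Z$, the residue $M\bmod w$ is known, while $M\bmod p$ is uniform as $R$ varies. The integer $\floor{M/p}$ is divisible by $w$ exactly when $M\bmod pw$ lies in $[0,p)$. Therefore
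\[
p\,\E_R1_{w\mid m_p(\sigma)}=\#\{0\leq j<p:j\equiv M\bmod w\}.
\]
This count is at most $2$, and equals $1$ except with probability $O(K\tau)$. Using \eqref{dA}, and then \eqref{predict}, we obtain
\[
|\mathcal I|\ll\E_{x,\sigma}\big|\E_w\chi(w)\hat g_w(\sigma)\big|+o(1)=\E_{x,\sigma}\big|\E_w\chi(w)F(x/(\sigma w))\big|+o(1).
\]
Fix $\sigma$ and all entries of $w$ but the first. The flatness of $F=F_1$, with \eqref{scale}, shows that the last average is $o(1)$.
\end{proof}

This completes the proof of Theorem~\ref{general}.

\section{Independence of the factorisations}\label{conseq}

\begin{proof}[Proof of Theorem~\ref{main}]
Regard $n$ as a Beatty sequence of slope $1$. The slopes $1,\alpha_1,\dots,\alpha_k$ have pairwise irrational ratios, and no $\alpha_i$ lies in the $\QQ$-span of the others. So Theorem~\ref{general}(a) removes $f_1,\dots,f_k$ one at a time. Uniformity holds because the functions may depend on $N$.
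\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For the first part, take each $f_i$ to be $1$ or $\lambda$ in Theorem~\ref{main}, and use the prime number theorem. For the second, take $f_i(n)=1_{P^+(n)\leq N^{1/u_i}}$ and use Dickman's theorem. The variables $\log P^+(n_i)/\log N$ thus tend in law to independent variables with a common continuous distribution, so all orderings are equally likely.

For the third part, we compute the joint characteristic function. Up to a factor of modulus one, it is $\E_{n\leq N}\prod_{j=1}^kz_j^{\omega(n_j)}$, where
\[
z_j=\exp\Big(\frac{2\pi ia_j}q+\frac{iy_j}{\sqrt{\log\log N}}\Big),\qquad a_j\in\mathbb Z/q\mathbb Z,\quad y_j\in\mathbb R .
\]
If all the $a_j$ vanish, Theorem~\ref{yip} gives the Gaussian limit. Otherwise some $z_j$ stays away from $1$, and we check \eqref{nonpret} for $z_j^{\omega}$. If $|t|\leq(\log N)^{-1/2}$, the primes up to $\exp((\log N)^{1/4})$ contribute $\gg\log\log N$. For the other $|t|\leq CN$, the Vinogradov--Korobov zero-free region gives $\sum p^{-1-it}=O(1)$ over $\exp((\log N)^{3/4})<p\leq N$. These primes then contribute $\gg\log\log N$. By Theorem~\ref{general}(b) the limit is zero, as required.
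\end{proof}

\section{Concluding Remarks}

The proof gives no rate of convergence. For $k\geq1$ no rate in Theorem~\ref{main} can hold for all slopes, since $\alpha_1$ may be extremely well approximated by rationals. It would be interesting to save a power of $\log N$ under a Diophantine condition. This should lead to a joint local limit theorem for the $\omega(\floor{\alpha_in+\beta_i})$.

The hypothesis that $\alpha_1$ lies outside the span of $1,\alpha_2,\dots,\alpha_k$ was used only in Section~\ref{decouple}, to separate $R_p$ from $R_p'$. It cannot simply be dropped from Theorem~\ref{general}(a): as noted in~\cite{TW}, $\floor{\sqrt2n}$ and $\floor{(\sqrt2+2)n}$ always have the same parity. For the Liouville function, Ter\"av\"ainen and Walker expect pairwise irrational ratios to suffice. We have not proved this. The slopes $1,\sqrt2,1+\sqrt2$ give the first case which our result does not cover.

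\end{document}
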